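\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\A}{\mathcal{A}}
\newcommand{\cyl}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\jet}{\mathbf{j}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{s}}

\title[Stable exponential mixing for Axiom A flows]{Thermodynamic formalism and stable exponential mixing for smooth Axiom A flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that exponential mixing holds on an open and dense set of $C^\infty$ Axiom A flows with no cycles, in every dimension, for every non-trivial basic set and the equilibrium measure of every H\"older potential. This is the $C^\infty$ case of a conjecture of Dolgopyat, and it improves the superpolynomial rate obtained by Field, Melbourne and T\"or\"ok. The same flows satisfy the prime orbit theorem with a power saving. For the proof, we develop the thermodynamic formalism of an induced system acting on jets of invariant manifolds.
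\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a $C^\infty$ vector field on a closed manifold $M$, let $g^t$ be its flow, and let $\mu$ be an invariant Borel probability measure. The correlation function of two observables $\psi_1,\psi_2$ is
\[
\rho(t):=\int\psi_1\cdot\psi_2\circ g^t\,d\mu-\int\psi_1\,d\mu\int\psi_2\,d\mu .
\]
We call $\mu$ exponentially mixing if for each $\beta\in(0,1]$ there are $C,c>0$ such that $|\rho(t)|\le C\|\psi_1\|_{C^\beta}\|\psi_2\|_{C^\beta}e^{-ct}$ for all $\psi_1,\psi_2\in C^\beta(M)$ and $t\geq0$. Bowen and Ruelle \cite{BR} asked whether mixing Axiom A flows have this property. Ruelle \cite{Ru1} and Pollicott \cite{Po} showed that they need not. It is then natural to ask whether slow mixing is exceptional. Dolgopyat conjectured that it is, in the sense that exponential mixing holds on an open and dense set of Axiom A flows (see \cite{Do1,Do2} and the discussions in \cite{ABV,FMT}).

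Exponential mixing has been proved under assumptions on the regularity of the invariant foliations by Dolgopyat \cite{Do1} and Stoyanov \cite{St1}. For contact Anosov flows it was proved by Liverani \cite{Li} for the volume, and by Stoyanov \cite{St2} for a class of Gibbs measures. Open sets of flows with exponentially mixing SRB measures were constructed in \cite{ABV,BW} under bunching conditions. Following \cite{Ts}, Tsujii and Zhang \cite{TZ} settled the case of transitive $C^\infty$ Anosov flows in dimension three. For general basic sets, Field, Melbourne and T\"or\"ok \cite{FMT}, building on \cite{Do2}, proved that superpolynomial mixing is open and dense (see \cite{LL} for a recent related result on singular flows). In this paper, we prove the conjecture for $C^\infty$ flows.

A compact invariant set $\Omega\subset M$ is called a non-trivial basic set if the following conditions hold:
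\begin{itemize}
\item[(B1)] $X$ has no zero in $\Omega$, and there is an invariant splitting $T_\Omega M=E^s\oplus\mathbb RX\oplus E^u$ such that $Dg^t|_{E^s}$ and $Dg^{-t}|_{E^u}$ contract exponentially.
\item[(B2)] $\Omega$ is the maximal invariant subset of one of its neighborhoods.
\item[(B3)] The flow on $\Omega$ is transitive, and $\Omega$ is not a single orbit.
\end{itemize}
Such a set has a continuation $\Omega_Y$ for all vector fields $Y$ near $X$. Each H\"older function $\phi$ on $\Omega$ has a unique equilibrium measure $\mu_\phi$. We denote its pressure by $P(\phi)$ and put $h:=P(0)$. Let $\Pi(T)$ be the number of prime periodic orbits in $\Omega$ of period at most $T$, and let $\operatorname{li}(x):=\int_2^xdu/\log u$.

\begin{thm}\label{thm main}
Let $\mathcal U$ be an open set of $C^\infty$ vector fields on which the continuation $\Omega_X$ of a non-trivial basic set is defined. There is a $C^\infty$-open and dense set $\mathcal G\subset\mathcal U$ such that the following hold for every $X\in\mathcal G$.
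\begin{itemize}
\item[(1)] For every H\"older potential $\phi$ on $\Omega_X$, the measure $\mu_\phi$ is exponentially mixing.
\item[(2)] There is $c>0$ such that $\Pi(T)=\operatorname{li}(e^{hT})+O(e^{(h-c)T})$.
\end{itemize}
\end{thm}

Axiom A flows with no cycles form an open set, on which the finitely many basic sets persist. Hence, on an open and dense subset of it, (1) and (2) hold for all non-trivial basic sets. Our proof uses many derivatives, and we do not obtain the conjecture in a fixed finite smoothness class.

The set $\mathcal G$ is described by a condition on jets. Choose $0<\lambda<\lambda'$ such that all the contraction rates in (B1) lie in a compact subinterval of $(\lambda,\lambda')$, and fix an integer
\begin{equation}\label{eq nu}
\nu\ge 8\lambda'/\lambda .
\end{equation}
The same choices work for all nearby vector fields. Let $J\to M$ be the bundle of $\nu$-jets of submanifolds of dimension $\dim E^u$. For $v\in\Omega$ let $W^{ss}(v)$ and $W^{uu}(v)$ be the strong stable and unstable manifolds, with their intrinsic topologies, and let $\jet(v)\in J$ be the jet of $W^{uu}(v)$ at $v$. We consider the following condition:
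\begin{itemize}
\item[(J)] There is $k_0\in\N$ such that, for every $v\in\Omega$, every $C^{k_0}$ function which is defined near $\jet(v)$ in $J|_{W^{ss}(v)}$ and vanishes on $\jet(\Omega)$ has zero differential at $\jet(v)$.
\end{itemize}

\begin{thm}\label{thm criterion}
If $X$ and $-X$ satisfy (J) on $\Omega$, then (1) and (2) of Theorem \ref{thm main} hold.
\end{thm}

We use an inducing argument like the one used by Arima \cite{Ar} for interval maps with parabolic fixed points. It applies when the pressure is strictly larger than the pressure of the orbits missed by the inducing scheme. The induced Gibbs measure then has exponential moments, and the induced system depends analytically on the parameter dual to the return time. In \cite{Ar} the missed orbits are the parabolic points. Here we induce on a very small rectangle, so that all return branches act as strong contractions on a single ball of jets, and the missed orbits form a subshift.

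The main difficulty is that these contractions are not conformal and the invariant foliations are only H\"older. Thus there is no uniform distortion estimate that locates the scale at which the temporal distance has a given size. We overcome this with a Harnack inequality (Theorem \ref{thm harnack}): outside a set of exponentially small measure, the $C^k$ norm of a smooth function pulled back to a cylinder is controlled by its minimum modulus there. That high derivatives decay quickly under rescaling is the principle behind Yomdin's theory \cite{Yo}. The approximation of the temporal distance by finite jets is related to the templates of \cite{Ts,TZ}. The cancellation mechanism is that of Dolgopyat \cite{Do1}, which we arrange as an induction on scales following Dyatlov and Jin \cite{DJ}. As in \cite{FMT}, the perturbations are made along homoclinic orbits.

The paper is organized as follows. Section \ref{sec prelim} constructs the induced system, and Section \ref{sec thermo} studies its Gibbs measures. Section \ref{sec osc} contains the main oscillatory estimate. We prove Theorem \ref{thm criterion} in Section \ref{sec mixing} and Theorem \ref{thm main} in Section \ref{sec generic}.

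\textbf{Notations.} The letters $C,c$ denote positive constants which may change from line to line. We write $a\ll b$ for $a\le Cb$, and $a\asymp b$ if $a\ll b\ll a$. For a map $f$ from a closed Euclidean ball to a normed space, $\|f\|_k:=\max_{i\le k}\sup|D^if|$. On a product of two balls, $\|f\|_{k,k}:=\max_{i,j\le k}\sup|D_1^iD_2^jf|$. Birkhoff sums are denoted by $S_n$, the number of letters of a word $w$ by $\#w$, and $\sqrt{-1}$ by $\ii$.

\section{Preliminary}\label{sec prelim}

We use the standard theory of hyperbolic sets (invariant manifolds, local product structure, structural stability) as presented in \cite{FH}. We begin with an elementary estimate.

\begin{lemma}\label{lem composition}
Let $B$ be a closed ball, $q\in B$, and let $F:B\to B$ satisfy $\|F-q\|_k\le\tau$. For $0\le j\le k$ and every $C^k$ map $f$ on $B$,
\[
\|f\circ F\|_k\le C\Big(\tau^j\|f\|_k+\max_{i<j}|D^if(q)|\Big).
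\]
The constant depends only on $k$, on $\dim B$ and on an upper bound for $\tau$.
\end{lemma}

\begin{proof}
Let $f_0$ be $f$ minus its Taylor polynomial of degree less than $j$ at $q$. On $F(B)$ we have $|D^if_0|\ll\tau^{\max\{j-i,0\}}\|f\|_k$. In the chain rule, $D^if_0$ is multiplied by $i$ derivatives of $F$, each of norm at most $\tau$. The polynomial gives the second term.
\end{proof}

The flow induces a $C^\infty$ flow $\hat g^t$ on $J$, and $\jet$ is continuous and equivariant. Along the fibers over $\jet(\Omega)$, the derivative of $\hat g^t$ is block triangular. Its diagonal blocks are the natural actions on $\operatorname{Sym}^i(E^u)^*\otimes(TM/E^u)$ for $1\le i\le\nu$, and these contract exponentially. Hence $\jet(\Omega)$ is a hyperbolic set for $\hat g^t$, and the local strong stable manifold $\hat W(v)$ of $\jet(v)$ is a neighborhood of $\jet(v)$ in $J|_{W^{ss}(v)}$. These manifolds depend continuously on $v$ and $X$ in the $C^\infty$ topology. All derivatives of positive order of $\hat g^t|_{\hat W(v)}$ decay as $t\to\infty$, at an exponential rate independent of the order and uniformly in $v$.

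Next, we recall the symbolic coding.

\begin{thm}[\cite{Bo}, \cite{BR}, {\cite[Chapter 9]{PP}}]\label{thm coding}
There are a transitive subshift of finite type $\Sigma_0$, a positive H\"older roof function $r_0$, and a finite-to-one H\"older semiconjugacy from the suspension flow onto $\Omega$ with the following properties.
\begin{itemize}
\item[(1)] Each central cylinder is mapped onto a rectangle in a smooth cross-section, which is the closure of its relative interior. Sequences with the same future (resp.\ past) are mapped into the same local weak stable (resp.\ unstable) manifold.
\item[(2)] Let $\phi$ be H\"older and let $\phi_0$ be its integral under the roof. Then $\phi_0-P(\phi)r_0$ has pressure zero, and $\mu_\phi$ is the image of the suspension of its Gibbs measure $m_0$.
\item[(3)] The numbers of prime periodic orbits of period at most $T$ of the two flows differ by $O(e^{(h-c)T})$.
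\end{itemize}
\end{thm}

Fix a sequence in $\Sigma_0$ coding a non-periodic point $v_0$. Take flow box coordinates $(s,u,t)$ centered at $v_0$, with $X=\partial_t$ and with the $s$- and $u$-axes tangent to $E^s(v_0)$ and $E^u(v_0)$. We make three choices, each sufficiently small depending on the previous ones: closed balls $D^s,D^u$ of radius $\delta_0$ about $0$ in these axes, a number $\delta_1\le1/4$, and a central cylinder $\cyl$ around the fixed sequence. Let $\mathcal R$ be the rectangle of $\cyl$, projected along the flow to $\{t=0\}$.

Let $\A$ be the countable set of first return loops to $\cyl$. The sequences in $\cyl$ that return infinitely often in both directions are dense in $\cyl$, and we identify them with the full shift $(\A^\Z,\sigma)$. We obtain $\pi:\A^\Z\to\mathcal R$ and a return time $r$ with $g^{r(\omega)}\pi(\omega)=\pi(\sigma\omega)$. For $w\in\A^n$ put $|w|:=\inf_{[w]}S_nr$. Then $S_nr=|w|+O(1)$ on $[w]$. Since $v_0$ is not periodic, $\inf r\to\infty$ as $\cyl$ shrinks.

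Write $\omega=(y,x)$, where $x=(\omega_0,\omega_1,\dots)$ and $y=(\omega_{-1},\omega_{-2},\dots)$. The notation $yw$ means that the word $w$ is appended to the past $y$ in chronological order. The local strong stable and unstable manifolds of $\pi(\omega)$ are graphs
\[
(u,t)=(\alpha_x^+(s),\beta^+_x(s)+\mathrm{const})\quad\text{and}\quad (s,t)=(\alpha_y^-(u),\beta^-_y(u)+\mathrm{const})
\]
over $D^s$ and $D^u$, with slopes at most $1/10$ and $\beta^+_x(0)=\beta^-_y(0)=0$. We call $\alpha_x^+$ a stable graph and $\alpha_y^-$ an unstable graph. For $\pi(\omega)=(s,u,0)$ define
\[
\chi^+(\omega):=\beta_x^+(s),\qquad \chi^-(\omega):=\beta^-_y(u),\qquad r^\pm:=r-\chi^\pm+\chi^\pm\circ\sigma .
\]
Since the flow permutes the strong leaves, $r^+$ depends only on $x$, and $r^-$ depends only on $y$ and $\omega_0$. We may assume $r,r^+\ge1$. There is $\vartheta\in(e^{-1},1)$ such that, if $\omega_i=\omega_i'$ for $|i|\le n$, then the values at $\omega$ and $\omega'$ of $r$, $\chi^\pm$ and $g^t\pi$ (for $0\le t\le r(\omega)$) differ by $O(\vartheta^n)$.

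We now let the return branches act on jets. Let $Z^-$ be the compact set of stable graphs through points of $\mathcal R$. For $\zeta\in Z^-$, a jet over $\zeta$ near $\jet(v_0)$ is described by a vector $p$. It consists of a point $s_p$ and the derivatives of orders $1,\dots,\nu$ at $u_p:=\zeta(s_p)$ of a graph $u\mapsto(s,t)$ through $(s_p,u_p,0)$. Let $(\alpha_p,\beta_p)$ be the polynomial graph of degree at most $\nu$ with this jet. Let $B^-$ be the closed ball of radius $\delta_1$ about the vector describing $\jet(v_0)$, and denote its center by $0$.

For $a\in\A$ let $a\zeta\in Z^-$ be the stable graph which the branch $a$ maps into $\zeta$. The flow $\hat g^t$ sends jets over $a\zeta$ to jets over $\zeta$, and we denote this map by $F^-_{\zeta,a}$. Up to a translation in $t$, the vectors $p$ are coordinates on the manifolds $\hat W(v)$. Hence $F^-_{\zeta,a}$ is an arbitrarily strong contraction of $B^-$ into itself if $\cyl$ is small. Reversing time, we define in the same way the set $Z^+$ of unstable graphs, the ball $B^+$ of jets $q$ of graphs $s\mapsto(u,t)$, and the maps $F^+_{\eta,a}$.

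Let $(Z,B,F)$ be either of these two systems. For $\zeta\in Z$ and $x\in\A^\N$ put
\[
\zeta_0:=\zeta,\qquad\zeta_{n+1}:=x_n\zeta_n,\qquad F_n:=F_{\zeta_0,x_0}\circ\dots\circ F_{\zeta_{n-1},x_{n-1}} .
\]
Let $\pi_\zeta(x)$ be the point of $\bigcap_nF_n(B)$, and let $\Lambda_\zeta$ be the closure of $\pi_\zeta(\A^\N)$. For example, $\pi^-_\zeta(y)$ is the jet of the strong unstable manifold at the intersection of $\zeta$ with the unstable graph of $y$. The properties of $\hat W$ and the continuity of $\jet$ give the following.
\begin{itemize}
\item[(S1)] There are constants $C_k\geq1$ $(k\ge0)$ such that $|DF_{\zeta,a}|\le e^{-2}$, $|(DF_{\zeta,a})^{-1}|\le e^{C_0|a|}$ and $\|DF_n\|_k\le C_ke^{-n}$.
\item[(S2)] $\pi_\zeta(x)$ is continuous in $\zeta$, uniformly in $x$.
\end{itemize}
By Theorem \ref{thm coding}(1) and the product structure, each stable or unstable slice of $\mathcal R$ is the closure of its relative interior. Thus (J) for $X$ and $-X$ implies the following for both systems.
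\begin{itemize}
\item[(S3)] If $f\in C^{k_0}(B)$ vanishes on $\Lambda_\zeta$, then so does $Df$.
\end{itemize}

The last lemma of this section expresses the transit time along a word through jets. Fix a past $y^*$ and a future $x^*$.

\begin{lemma}\label{lem phase}
Let $w\in\A^n$, let $\zeta$ be the stable graph of $wx^*$, and let $\eta$ be the unstable graph of $y^*w$. There is a real function $K_w\in C^\infty(B^-\times B^+)$ with the following properties, uniformly in $w$.
\begin{itemize}
\item[(1)] For each $k$, $\|D_1D_2K_w\|_{k,k}$ is bounded. Moreover, $\inf|D_1D_2K_w|\gg e^{-\lambda'|w|}$.
\item[(2)] Up to adding a function of $y$ and a function of $x$,
\[
(S_nr-\chi^-+\chi^+\circ\sigma^n)(y,wx)=K_w(\pi^-_\zeta y,\pi^+_\eta x)+O(e^{-\lambda\nu|w|}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We use Shilnikov's cross form of the return map \cite{Sh}. For $(s,u')\in D^s\times D^u$ there is a unique orbit segment which shadows the word $w$ and goes from a point $(s,\su_w(s,u'),0)$ to a point $(\sv_w(s,u'),u',0)$. Let $\tau_w(s,u')$ be its duration. The usual cone estimates give $|D\su_w|,|D\sv_w|\le1/10$ and
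\begin{equation}\label{eq cross}
|D_2\su_w|,\ |D_1\sv_w|\ll e^{-\lambda|w|},\qquad |(D_2\su_w)^{-1}|\ll e^{\lambda'|w|}.
\end{equation}
Moreover, the derivatives of each positive order of $\su_w,\sv_w,\tau_w$ are bounded independently of $w$. Indeed, insert cross-sections at times about one apart. The sequence of crossing points is the fixed point of a uniform contraction of $\ell^\infty$ with uniformly bounded derivatives. Hence its derivatives of each order in $(s,u')$ are bounded. The first derivative of a crossing point decays exponentially with its distance from the two ends, and by interpolation so do the higher ones. Summing the transit times gives the claim for $\tau_w$.

For $(p,q)\in B^-\times B^+$, the maps $\alpha_p:D^u\to D^s$ and $\alpha_q:D^s\to D^u$ have slopes at most $1/10$. Hence the equations
\begin{equation}\label{eq fixed}
(u,s')=(\su_w,\sv_w)(\alpha_p(u),u'),\qquad u'=\alpha_q(s')
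\end{equation}
have a unique solution, by the contraction principle. Define
\[
K_w(p,q):=\tau_w(\alpha_p(u),u')-\beta_p(u)+\beta_q(s').
\]
The upper bounds in (1) follow from the implicit function theorem.

For the lower bound, first vary $p$ by adding a linear form $l(\,\cdot-u_p)$ to $\beta_p$. This does not affect \eqref{eq fixed}, so the derivative of $K_w$ in this direction is $-l(u-u_p)$. Now move the base point of $q$ along $\eta$, with unit speed in the $u$-coordinate, keeping the other coordinates of $q$ fixed. Then $|\dot\alpha_q|\ge99/100$. Differentiating \eqref{eq fixed} gives $|\dot u'|\ge1/2$ and $|\dot u|\ge|D_2\su_w\,\dot u'|/2\gg e^{-\lambda'|w|}$. Since $l$ is arbitrary, (1) follows.

For (2), let $p=\pi^-_\zeta y$ and $q=\pi^+_\eta x$. In the definition of $K_w$, replace the polynomial graphs by the strong manifolds having these jets. The result is the left-hand side of (2) plus $\beta_y^-(u_p)-\beta^+_x(s_q)$, where $s_q$ is the $s$-coordinate of the base point of $q$. Since the points of $\zeta$ shadow $w$, we have $u_p=\su_w(s_p,u'')$ for some $u''\in D^u$. Hence \eqref{eq cross} shows that the solution satisfies $|u-u_p|\ll e^{-\lambda|w|}$, and likewise $|s'-s_q|\ll e^{-\lambda|w|}$. By Taylor's formula it solves \eqref{eq fixed} up to an error $O(e^{-\lambda\nu|w|})$, and the same error bound holds for $\beta_p$ and $\beta_q$. This proves (2).
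\end{proof}

\section{Thermodynamic formalism}\label{sec thermo}

In Sections \ref{sec thermo}--\ref{sec mixing} we assume (J) for $X$ and $-X$, and we fix a H\"older potential $\phi$. Let $m$ be the normalized restriction of $m_0$ to $\cyl$, regarded as a $\sigma$-invariant measure on $\A^\Z$. Its suspension by $r$ projects to $\mu_\phi$. Let $m^+$ and $m^-$ be the laws of $x$ and $y$.

Pass to a block presentation of $\Sigma_0$ in which $\cyl$ is a symbol, and sum the normalized one-sided potential of $m_0$ along each loop. This gives a function $\varphi$ on $\A^\N$ with $\sum_ae^{\varphi(ax)}=1$, which is cohomologous to $\int_0^r\phi(g^t\pi)\,dt-P(\phi)r$. After increasing $\vartheta$, its oscillation on cylinders of length $n\geq1$ is $O(\vartheta^n)$. We have
\begin{equation}\label{eq gibbs}
m[w]\asymp e^{S_{\#w}\varphi(wx)}\qquad\text{and}\qquad m[ww']\asymp m[w]\,m[w'].
\end{equation}
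The next lemma is the counterpart of \cite[Lemmas 3.1 and 3.2]{Ar}.

\begin{lemma}\label{lem gap}
There is $\epsilon_0>0$ such that $\sum_{a\in\A}m[a]e^{\epsilon_0|a|}<\infty$.
\end{lemma}

\begin{proof}
Let $\Sigma_1\subset\Sigma_0$ be the subshift of sequences that never enter $\cyl$. If it is empty, then $\A$ is finite. Otherwise $\phi_0-P(\phi)r_0$ has an equilibrium measure on $\Sigma_1$, and this measure is not $m_0$. By the uniqueness of $m_0$, the pressure on $\Sigma_1$ is negative. It stays negative for $\phi_0-(P(\phi)-\epsilon_0)r_0$ if $\epsilon_0$ is small.

Consider the total weight, for this last potential, of the orbit segments of length $n$ that avoid $\cyl$. All limits of their empirical measures are carried by $\Sigma_1$. By the proof of the variational principle, the total weight therefore decays exponentially in $n$. By the Gibbs property, the weight of a loop $a$ is comparable to $m[a]e^{\epsilon_0|a|}$.
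\end{proof}

By \eqref{eq gibbs} and Lemma \ref{lem gap}, for every finite set $I$ of indices,
\begin{equation}\label{eq moment}
\int\exp\Big(\epsilon_0\sum_{i\in I}|x_i|\Big)\,dm^\pm(x)\le C^{\#I}.
\end{equation}
Also $\sum_ae^{(\varphi+\epsilon r^+)(ax)}\le1+C\epsilon$ for $0\le\epsilon\le\epsilon_0/2$, and hence
\begin{equation}\label{eq moment2}
\sum_{w\in\A^n}m[w]e^{\epsilon|w|}\ll e^{C\epsilon n}.
\end{equation}

In the rest of this section, $(Z,B,F)$ is either of the two systems, equipped with the corresponding measure $m^\pm$. Maps $f$ on $B$ may take values in any normed space, and the constants do not depend on that space.

\begin{lemma}\label{lem dichotomy}
Let $A\ge1$. For every sufficiently large $k$ there are $G\in\N$, $R\geq1$ and a finite set $W\subset\A^\N$ such that the following hold for all $\zeta$, $x$ and $f\in C^k$.
\begin{itemize}
\item[(1)] $\|f\circ F_G\|_k\le e^G\|f\|_k$.
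\item[(2)] If $|f|\le\|f\|_k/R$ on $\pi_\zeta(W)$, then $\|f\circ F_G\|_k\le e^{-(4A+1)G}\|f\|_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an integer $j\ge4A+2$ and let $k\ge j+k_0$. We claim that for every $\epsilon>0$ there are $R$ and $W$ such that, for all $\zeta$,
\[
\|f\|_k\le1\ \text{ and }\ |f|\le1/R\text{ on }\pi_\zeta(W)\quad\Longrightarrow\quad\max_{i<j}|D^if|\le\epsilon\text{ on }\Lambda_\zeta .
\]
Composing with linear functionals, we may assume that $f$ is real. Suppose that the claim fails. Let $R\to\infty$ and let $W$ increase to a dense set. By compactness and (S2), we obtain $\zeta\in Z$ and $f\in C^{k-1}(B)$ such that $f$ vanishes on $\Lambda_\zeta$ but some $D^if$ with $i<j$ does not. This contradicts (S3), applied repeatedly.

Now apply Lemma \ref{lem composition} with $q=\pi_\zeta(x)$ and $\tau\ll e^{-G}$. It gives $\|f\circ F_G\|_k\ll\|f\|_k$ in general, and $\|f\circ F_G\|_k\ll(e^{-jG}+\epsilon)\|f\|_k$ under the hypothesis of (2). Choose $G$ large and then $\epsilon$ small.
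\end{proof}

\begin{thm}\label{thm harnack}
Let $A\ge1$. For every sufficiently large $k$ there are $C,c>0$ with the following property. If $\zeta\in Z$, $n\in\N$ and $\|f\|_k\le e^{An}$, then
\begin{equation}\label{eq harnack}
\|f\circ F_n\|_k\le C\max\Big\{1,\inf_B|f\circ F_n|\Big\}
\end{equation}
for all $x$ outside a set of measure at most $Ce^{-cn}$.
\end{thm}

\begin{proof}
Take $G,R,W$ from Lemma \ref{lem dichotomy}. We may assume $n\ge G$. Put $I:=\lfloor n/G\rfloor$ and $f_i:=f\circ F_{iG}$ for $0\le i\le I$. By Lemma \ref{lem composition} and (S1),
\begin{equation}\label{eq monotone}
\|f\circ F_n\|_k\ll\|f_i\|_k .
\end{equation}
Call $i<I$ regular if $|f_i(\pi_{\zeta_{iG}}x')|>\|f_i\|_k/R$ for some $x'\in W$, and in that case fix such an $x'$. This depends only on the first $iG$ letters of $x$. If at most $I/2$ indices are regular, then Lemma \ref{lem dichotomy} gives $\|f_I\|_k\le e^{An-2AGI}\le1$, and \eqref{eq harnack} follows from \eqref{eq monotone}.

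Fix $G'$ with $e^{-2G'}\le1/(2R)$. Call a regular index $i$ a success if $iG+G'\le n$ and $\sigma^{iG}x$ agrees with $x'$ in its first $G'$ letters. The composition given by these letters maps $B$ into the ball of radius $e^{-2G'}$ about $\pi_{\zeta_{iG}}(x')$, where $|f_i|\ge\|f_i\|_k/(2R)$. Thus one success implies $\inf|f\circ F_n|\ge\|f_i\|_k/(2R)$, and \eqref{eq harnack} follows again.

Test the regular indices in increasing order, skipping those within distance $G'$ of the last one tested. By \eqref{eq gibbs}, each test succeeds with conditional probability bounded below. If more than $I/2$ indices are regular, then at least $cn-C$ tests are made. The probability that this many tests all fail is exponentially small in $n$.
\end{proof}

\section{Oscillatory integrals}\label{sec osc}

This section is devoted to the following fractal uncertainty principle.

\begin{thm}\label{thm fup}
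For every $A_0\ge1$ there are $k\in\N$ and $C,c>0$ with the following property. Let $\zeta\in Z^-$, $\eta\in Z^+$ and $N\ge1$. Let $K\in C^\infty(B^-\times B^+)$ be real, and suppose that $H:=D_1D_2K$ satisfies
\[
\inf|H|\ge e^N\qquad\text{and}\qquad\|H\|_{k,k}\le e^{A_0N}.
\]
Then, for all measurable functions $f_1,f_2$ of modulus at most $1$,
\[
\Big|\iint e^{\ii K(\pi^-_\zeta y,\pi^+_\eta x)}f_1(y)f_2(x)\,dm^-(y)\,dm^+(x)\Big|\le Ce^{-cN}.
\]
\end{thm}

We may assume that $N$ is large. Probabilities refer to $m^-\times m^+$, and an event is called likely if its complement has probability $O(e^{-cN})$. Let $F^-_i$ and $F^+_j$ be the compositions defined by $(\zeta,y)$ and $(\eta,x)$. Put
\[
K_{i,j}:=K\circ(F_i^-\times F_j^+),\qquad H_{i,j}:=D_1D_2K_{i,j},\qquad \|H_{i,j}\|:=\|H_{i,j}\|_{k,k}.
\]
For $i',j'\ge0$, the chain rule and (S1) give
\begin{equation}\label{eq decay}
\sup|H_{i+i',j+j'}|\le e^{-2(i'+j')}\sup|H_{i,j}|,\qquad\|H_{i+i',j+j'}\|\ll e^{-i'-j'}\|H_{i,j}\| .
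\end{equation}
We call $(i,j)$ an $R$-good pair if $\|H_{i,j}\|\le R$ and $|H_{i,j}|\ge1$ at some point of $\Lambda^-_{\zeta_i}\times\Lambda^+_{\eta_j}$. This depends only on the first $i$ letters of $y$ and the first $j$ letters of $x$.

\begin{lemma}\label{lem many}
There are $k\ge k_0+2$ and $R,c'>0$, independent of $\zeta,\eta,N,K$, for which it is likely that at least $c'N$ integers $i$ are first coordinates of $R$-good pairs.
\end{lemma}

\begin{proof}
By \eqref{eq moment} there is $L\geq1$ such that $n$ given letters have total length greater than $Ln$ with probability at most $e^{-n}$. Put
\[
c_1:=1/(8C_0L),\qquad A:=4A_0/c_1+4C_0L+1 .
\]
Choose $k\ge k_0+2$ so that Theorem \ref{thm harnack} holds for both systems with $3A$ in place of $A$.

\emph{Step 1: a level curve.} Put $p_i:=\pi^-_{\zeta_i}(\sigma^iy)$, $q_j:=\pi^+_{\eta_j}(\sigma^jx)$ and $\ell(i,j):=|H_{i,j}(p_i,q_j)|$. By (S1),
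\begin{equation}\label{eq ell}
e^{-C_0|y_i|}\le\frac{\ell(i+1,j)}{\ell(i,j)}\le e^{-2},\qquad e^{-C_0|x_j|}\le\frac{\ell(i,j+1)}{\ell(i,j)}\le e^{-2}.
\end{equation}
For $c_1N\le i\le2c_1N$ let $j(i)$ be the least $j$ with $\ell(i,j)\le1$. Since $e^N\le\ell(0,0)\le e^{A_0N}$, it is likely that $2c_1N<j(i)\le A_0N$ for all these $i$. By \eqref{eq ell}, for each $j\geq1$ at most $1+C_0|x_{j-1}|$ integers $i$ satisfy $j(i)=j$.

\emph{Step 2: bad intervals.} Let $n_0$ be a large power of $2$, and let $n\ge n_0$. Write $F^-_{i,n}$ for the composition defined by the state $\zeta_i$ and the letters $y_i,\dots,y_{i+n-1}$, and define $F^+_{j,n}$ similarly. Consider the pairs $(i,j)$ with
\begin{equation}\label{eq range}
1\le\|H_{i,j}\|\le e^{2An}.
\end{equation}
By \eqref{eq decay}, each row and each column contains $O(n)$ such pairs.

For fixed $y$, call the interval $(j,j+2n]$ \emph{$x$-bad} in either of two cases. The first is $|x_j|+\dots+|x_{j+2n-1}|>2Ln$. The second is that, for some $i$ satisfying \eqref{eq range}, inequality \eqref{eq harnack} fails for the composition $F^+_{j,n}$ and the map
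\[
B^+\ni q\longmapsto H_{i,j}(F^-_{i,n}(\cdot),q)\in C^k(B^-).
\]
This map has $C^k$ norm at most $Ce^{2An}\le e^{3An}$.

For fixed $x$, call $(i,i+2n]$ \emph{$y$-bad} if $|y_i|+\dots+|y_{i+2n-1}|>2Ln$ or if, for some $j$ satisfying \eqref{eq range}, inequality \eqref{eq harnack} fails for $F^-_{i,n}$ and the map $p\mapsto H_{i,j}(p,q_j)$.

Fix $y$. Whether $(j,j+2n]$ is $x$-bad depends only on the first $j+2n$ letters of $x$. By Theorem \ref{thm harnack} and \eqref{eq gibbs}, its conditional probability given the first $j$ letters is at most $e^{-cn}$, where $c$ does not depend on the large number $n_0$.

Let $\epsilon>0$, and suppose that more than $\epsilon N$ integers in $[0,A_0N]$ are right endpoints of $x$-bad intervals. A greedy choice from the right gives disjoint $x$-bad intervals of total length at least $\epsilon N$. A given disjoint family of this total length consists of bad intervals with probability at most $e^{-c\epsilon N/2}$. The number of families is at most $\exp(CNn_0^{-1}\log n_0)$. Thus, for $n_0$ large depending on $\epsilon$, it is likely that there are at most $\epsilon N$ such endpoints. The same argument, with $x$ fixed, applies to $y$-bad intervals.

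If $\epsilon$ is small, then by \eqref{eq moment} and a union bound it is also likely that
\[
\sum_{j\in I}(1+C_0|x_{j-1}|)\le c_1N/4\quad\text{for all }I\subset[1,A_0N]\text{ with }\#I\le\epsilon N .
\]
Fix such an $\epsilon\le c_1/8$, and then fix $n_0$. By Step 1, it is likely that at least $c_1N/2$ integers $i\in[c_1N,2c_1N]$ have the following property: no $y$-bad interval ends at $i$, and no $x$-bad interval ends at $j(i)$.

\emph{Step 3: descent.} Take such an $i$ and put $j=j(i)$. Let $n_0\le n\le c_1N/2$, and suppose that $\|H_{i',j'}\|\le e^{2An}$, where $(i',j'):=(i-2n,j-2n)$. Since $\ell(i',j')\ge\ell(i,j-1)>1$, the pair $(i',j')$ satisfies \eqref{eq range}. We apply \eqref{eq harnack} in $q$, then in $p$, and finally use \eqref{eq ell}. This gives
\[
\|H_{i-n,j-n}\|\ll\max\big\{1,\|H_{i',j'}(F^-_{i',n}(\cdot),q_{j'})\|_k\big\}\ll\ell(i',j')\le e^{4C_0Ln}.
\]
The implied constants do not depend on $n_0$. Hence $\|H_{i-n,j-n}\|\le e^{An}$ if $n_0$ is large, which is our supposition with $n/2$ in place of $n$.

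By \eqref{eq decay} and the choice of $A$, the supposition holds when $n$ is the power of $2$ in $(c_1N/4,c_1N/2]$. By descending induction, $\|H_{i-n_0,j-n_0}\|\le R:=e^{An_0}$. Since $\ell(i-n_0,j-n_0)>1$, the pair $(i-n_0,j-n_0)$ is $R$-good.
\end{proof}

From now on, good means $R$-good for this $R$. Let $\E_j$ be the conditional expectation for $m^+$ given the first $j$ letters of $x$. For $p\in B^-$ and a tangent vector $v$, define
\begin{gather*}
\Psi_j(p):=\E_j\big[e^{\ii(K(p,\pi_\eta^+x)-K(p,F_j^+0))}f_2(x)\big],\\
|v|_{j,p}:=\sup_{q\in B^+}|H_{0,j}(p,q)(v,\cdot)| .
\end{gather*}
Let $V(i,j)$ be the least $V\ge0$ such that
\[
|\Psi_j(p)|\le V\quad\text{and}\quad|D\Psi_j(p)v|\le V|v|_{j,p}\qquad\text{for all }p\in F_i^-(B^-)\text{ and all }v .
\]
For $i=\infty$ we require this only at $p=\pi^-_\zeta(y)$. Then $V(i,j)\le1$, and $V(i,j)$ is non-increasing in $i$.

For $j'>j$ we have $\Psi_j=\E_j[e^{\ii\theta}\Psi_{j'}]$, where $\theta(p):=K(p,F^+_{j'}0)-K(p,F^+_j0)$. Moreover, $|D\theta(p)v|\le\delta_1|v|_{j,p}$ and $|v|_{j',p}\le e^{-2}|v|_{j,p}$. Since $\delta_1+e^{-2}\le1/2$, on $F_i^-(B^-)$ we obtain
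\begin{equation}\label{eq recursion}
|\Psi_j(p)|\le\E_jV(i,j'),\qquad|D\Psi_j(p)v|\le\tfrac12\,\E_jV(i,j')\,|v|_{j,p}.
\end{equation}
In particular, $V(i,j)^2\le\E_j[V(i,j')^2]$. At good pairs this can be improved.

\begin{lemma}\label{lem gain}
There are $G,G'\in\N$, $\epsilon\in(0,1/2)$ and a finite set of words of length $G'$, independent of $\zeta,\eta,N,K,f_2$, with the following property. To each good pair $(i,j)$ one can assign one of these words, depending only on the first $i$ letters of $y$ and the first $j$ letters of $x$, so that
\[
V(i+G',j)^2\le(1-\epsilon)\,\E_j[V(i,j+G)^2]
\]
whenever $\sigma^iy$ begins with that word.
\end{lemma}

\begin{proof}
We first claim that there are $\delta>0$ and finite sets $W^\pm\subset\A^\N$ such that, for every good pair, some $p,p'\in\pi^-_{\zeta_i}(W^-)$ and $q,q'\in\pi^+_{\eta_j}(W^+)$ satisfy $|e^{\ii\Delta}-1|\ge\delta$, where
\[
\Delta:=K_{i,j}(p,q)-K_{i,j}(p,q')-K_{i,j}(p',q)+K_{i,j}(p',q').
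\]
Suppose not. Subtract functions of one variable so that the phases vanish when $p=0$ or $q=0$. They are then bounded in the norm $\|\cdot\|_{k+1,k+1}$. As in the proof of Lemma \ref{lem dichotomy}, we obtain limit states and a limit phase $\bar K$ for which $e^{\ii\Delta}=1$ whenever $p,p'\in\Lambda^-$ and $q,q'\in\Lambda^+$, while $D_1D_2\bar K\ne0$ at a point of $\Lambda^-\times\Lambda^+$. Applying (S3) in $p$ gives $D_1\bar K(p,q)=D_1\bar K(p,q')$ on these sets. Applying (S3) in $q$ then gives $D_1D_2\bar K=0$ on $\Lambda^-\times\Lambda^+$. This contradiction proves the claim.

Fix a good pair and such points $p,p',q,q'$. For $w\in\A^G$ let $\varpi_w$ be the conditional probability that $\sigma^jx$ begins with $w$. Let $V_w$ and $\gamma_w$ be the values of $V(i,j+G)$ and $(e^{\ii\theta}\Psi_{j+G})\circ F^-_i$ on this event. Put $\gamma:=\Psi_j\circ F_i^-$ and $\bar V^2:=\sum_w\varpi_wV_w^2$. We may assume $\bar V>0$. Since $\gamma=\sum_w\varpi_w\gamma_w$,
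\begin{equation}\label{eq variance}
\bar V^2-|\gamma|^2=\sum_w\varpi_w(V_w^2-|\gamma_w|^2)+\sum_w\varpi_w|\gamma_w-\gamma|^2,
\end{equation}
and all terms on the right are non-negative.

Let $w,w'$ consist of the first $G$ letters of the sequences defining $q,q'$. By \eqref{eq gibbs}, $\varpi_w,\varpi_{w'}\ge\varpi$ for some $\varpi>0$ depending on $G$. Suppose that $|\gamma|^2\ge(1-2\epsilon)\bar V^2$ at both $p$ and $p'$, where $\epsilon/\varpi$ is small. By \eqref{eq variance}, $V_w,V_{w'}\le2\bar V$, and at $p$ and $p'$ the functions $\gamma_w,\gamma_{w'}$ differ from $\gamma$ by at most $\sqrt{2\epsilon/\varpi}\,\bar V$. Hence the argument of
\[
\gamma_w(p)\,\overline{\gamma_{w'}(p)}\,\overline{\gamma_w(p')}\,\gamma_{w'}(p')
\]
is $O(\sqrt{\epsilon/\varpi})$ modulo $2\pi$.

On the other hand, for the words $w$ and $w'$ the function $\Psi_{j+G}\circ F_i^-$ has modulus at least $\bar V/2$ at $p$ and Lipschitz constant at most $2\bar VRe^{-2G}$. The compositions defined by $\eta_j$ and these words send $0$ to within $e^{-2G}$ of $q$ and $q'$. Thus the same argument is $\Delta+O(Re^{-2G})$ modulo $2\pi$. Choosing $G$ large and then $\epsilon$ small, we contradict the claim.

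Therefore $|\gamma|^2<(1-2\epsilon)\bar V^2$ at one of $p,p'$. We assign to $(i,j)$ the first $G'$ letters of the sequence defining that point. By \eqref{eq recursion}, $\gamma$ has Lipschitz constant at most $R\bar V$. So, for $G'$ large, $|\Psi_j|^2\le(1-\epsilon)\bar V^2$ on $F^-_{i+G'}(B^-)$ whenever $\sigma^iy$ begins with this word. The required bound for $D\Psi_j$ is contained in \eqref{eq recursion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm fup}]
Call a good pair $(i,j)$ successful if $\sigma^iy$ begins with the word assigned to it. Fix $x$ and reveal $y$ letter by letter. Whenever the current index $i$ is the first coordinate of a good pair and is at least $G'$ beyond the last tested index, test the good pair $(i,j)$ with least $j$. By \eqref{eq gibbs}, each test succeeds with conditional probability bounded below. By Lemma \ref{lem many} and Azuma's inequality, it is likely that at least $cN$ integers are first coordinates of successful pairs.

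Now fix $y$ and reveal $x$. Define states $(\iota,\tau)$, starting from $(\infty,0)$, by the following rule. If there is a successful pair $(i,\tau)$ with $i+G'\le\iota$, select the one with largest $i$ and move to $(i,\tau+G)$. Otherwise move to $(\iota,\tau+1)$. We stop when $\tau>A_0N$; by \eqref{eq decay} there are no good pairs beyond this time. Let $Q$ count the selections made. By \eqref{eq recursion} and Lemma \ref{lem gain}, $(1-\epsilon)^QV(\iota,\tau)^2$ is a submartingale. Hence, with $Q$ now denoting the final count,
\begin{equation}\label{eq submartingale}
|\Psi_0(\pi^-_\zeta y)|^2\le V(\infty,0)^2\le\int(1-\epsilon)^{Q}\,dm^+ .
\end{equation}

It remains to bound $Q$ from below. By \eqref{eq decay}, good pairs $(i,j)$ and $(i',j')$ with $i\le i'$ and $j\le j'$ satisfy $i'-i\le\log R$. Let $(i',j')$ be successful. One possibility is that $j\le j'<j+G$ for a selected pair $(i,j)$. This accounts for at most $G(1+\log R)$ values of $i'$ per selection. Otherwise the time $j'$ was visited without a selection. Then the last pair $(i,j)$ selected before that time satisfies $i-G'<i'\le i+\log R$. In both cases each selection accounts for a bounded number of values of $i'$. So it is likely that $Q\ge cN$.

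The integral in the theorem is at most $\int|\Psi_0(\pi^-_\zeta y)|\,dm^-$. The result follows from \eqref{eq submartingale} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Exponential mixing and periodic orbits}\label{sec mixing}

In this section, we prove Theorem \ref{thm criterion}. Fix $\beta\in(0,1]$ and replace $\vartheta$ by $\vartheta^\beta$. Let $\mathcal F$ be the space of bounded functions on $\A^\N$ that are Lipschitz for the metric $\vartheta^{\min\{i:\,x_i\ne x_i'\}}$. Put
\[
\|f\|_{(b)}:=\|f\|_\infty+\frac{\operatorname{Lip}(f)}{1+|b|},\qquad \LL_\xi f(x):=\sum_{a\in\A}e^{(\varphi-\xi r^+)(ax)}f(ax),
\]
and $\|f\|:=\|f\|_{(0)}$. We always write $b=\operatorname{Im}\xi$. By Lemma \ref{lem gap}, $\LL_\xi$ is a holomorphic family of operators on $\mathcal F$ for $\operatorname{Re}\xi>-\epsilon_0$. If $|\operatorname{Re}\xi|\le\epsilon\le\epsilon_0/2$, then bounded distortion and \eqref{eq moment2} give
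\begin{gather}
\|\LL_\xi^nf\|_{(b)}\ll e^{C\epsilon n}\big(\|f\|_\infty+\vartheta^n\|f\|_{(b)}\big),\label{eq LY}\\
\|\LL_\xi^j\LL_0^{n-j}1_{[w]}\|\ll(1+|b|)\,m[w]\,e^{\epsilon|w|}\qquad(w\in\A^n,\ 0\le j\le n).\label{eq cylinder}
\end{gather}

\begin{prop}\label{prop dolgopyat}
There are $C',c>0$ such that $\|\LL_{\ii b}^nf\|_\infty\le|b|^{-c}\|f\|_{(b)}$ for all large $|b|$, all $n\ge C'\log|b|$ and all $f\in\mathcal F$.
\end{prop}

\begin{proof}
Put $T:=(\log|b|)/(4\lambda')$. Choose $n_1\asymp\log|b|$ with $n_1\ge T+1$ and $\vartheta^{n_1}\le|b|^{-2}$. Since $\LL_{\ii b}$ does not increase the supremum norm, it suffices to treat $n=3n_1$. Let $\|f\|_{(b)}\le1$ and $x'\in\A^\N$.

Write each word of length $n$ as $w'ww''$, where $\#w'=n_1$ and $w$ is the shortest following word with $|w|\ge T$. Then $\#w''\ge n_1$. By \eqref{eq moment} and \eqref{eq moment2}, for a small constant $c_2>0$ the words with $|w|>2T$ or $\#w<c_2T$ contribute $O(|b|^{-c})$ to $\LL^n_{\ii b}f(x')$. We discard them and fix one of the remaining words $w$.

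For $\omega=(y^*,w'ww''x')$ and $n_2=\#w$, the definition of $r^\pm$ gives
\begin{align*}
S_nr^+(\omega)={}&(\chi^--\chi^+)(\omega)+S_{n_1}r^-(\omega)+S_{\#w''}r^+(w''x')\\
&+(S_{n_2}r-\chi^-+\chi^+\circ\sigma^{n_2})(y^*w',ww''x').
\end{align*}
The first two terms depend only on $w'$, up to an error $O(\vartheta^{n_1})$. The third does not depend on $w'$. To the last we apply Lemma \ref{lem phase}(2), whose error is $O(|b|^{-2})$ by \eqref{eq nu}. Let $y$ be any past ending with $w'$, and let $x\in[w'']$. Replacing $y^*w'$ and $w''x'$ by $y$ and $x$ changes the value of $K_w$ by $O(e^{-2n_1})$.

Furthermore, $f(w'ww''x')$ depends on $w''$ only through an error $O(|b|^{-1})$, and $S_{n_1}\varphi(w'ww''x')$ only through an error $O(\vartheta^{n_2})$. By \eqref{eq gibbs}, the term of $\LL^n_{\ii b}f(x')$ indexed by $w'ww''$ is therefore
\[
m[w']\,m[w]\,m[w'']\Big(f_1(w')f_2(w'')e^{-\ii bK_w(\pi^-_\zeta y,\pi^+_\eta x)}+O(|b|^{-c})\Big).
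\]
Here $f_1$ and $f_2$ depend also on $w,x',b,f$, and are uniformly bounded.

By Lemma \ref{lem phase}(1), the phase $K=-bK_w$ satisfies $\inf|H|\gg|b|^{1/2}$ and $\|H\|_{k,k}\ll|b|$. Thus Theorem \ref{thm fup} applies with $N=\frac13\log|b|$ and $A_0=4$, and the sum over $w',w''$ is $O(m[w]|b|^{-c})$. Since the cylinders $[w]$ are disjoint, summing over $w$ completes the proof.
\end{proof}

\begin{prop}\label{prop resolvent}
For small $\epsilon>0$, the operator $(1-\LL_\xi)^{-1}$ is meromorphic on $|\operatorname{Re}\xi|\le\epsilon$, has no pole other than $\xi=0$, and has norm $O(|b|^2)$ for $|b|\ge1$.
\end{prop}

\begin{proof}
Let $|b|$ be large, $n=\lceil2C'\log|b|\rceil$ and $\|f\|_{(b)}\le1$. On the disc of radius $\epsilon_0/2$ about $\ii b$, the holomorphic function $\xi\mapsto\LL_\xi^nf(x)$ is bounded by $|b|^C$. On the vertical diameter it is $O(|b|^{-c})$, by Proposition \ref{prop dolgopyat}. By the two-constants theorem it is $O(|b|^{-c/2})$ on a concentric disc whose radius does not depend on $b$. Using \eqref{eq LY}, for small $\epsilon$ and $|\operatorname{Re}\xi|\le\epsilon$ we obtain
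\[
\|\LL_\xi^{2n}\|_{(b)}\le Ce^{C\epsilon n}(|b|^{-c/2}+\vartheta^n)\le1/2 .
\]
Together with \eqref{eq LY}, this gives the bound for large $|b|$.

Let $E_nf:=\sum_{w\in\A^n}f(wx^*)1_{[w]}$. The operator $\LL_\xi^nE_n$ is compact by \eqref{eq cylinder}, and $\|\LL^n_\xi(1-E_n)\|\ll(1+|b|)e^{C\epsilon n}\vartheta^n$. So the essential spectral radius of $\LL_\xi$ is less than $1$. For $\operatorname{Re}\xi>0$ the operator strictly contracts the supremum norm, so its spectral radius is less than $1$. The analytic Fredholm theorem now gives meromorphy.

Suppose that $\LL_{\ii b}f=f$ with $b\ne0$ and $f\ne0$. On $L^2(m^+)$, the operator $\LL_{\ii b}$ is the adjoint of the isometry $f\mapsto e^{\ii br^+}f\circ\sigma$. Hence $f=e^{\ii br^+}f\circ\sigma$. Then $\LL_{\ii jb}(f^j)=f^j$ for all $j\geq1$, which is impossible for large $j$. Thus $0$ is the only pole on the imaginary axis, and we conclude by decreasing $\epsilon$.
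\end{proof}

The remaining arguments follow the Laplace transform method of \cite{Po,Do1,PS}. We include them because the roof function is unbounded.

\begin{lemma}\label{lem laplace}
Let $\rho$ be a bounded real measurable function on $[0,\infty)$ with $\rho(t+\tau)\ge\rho(t)-C\tau^\beta$ for $t\geq0$ and $0\le\tau\le1$. Suppose that its Laplace transform $\hat\rho$ extends holomorphically to $|\operatorname{Re}\xi|\le\epsilon$ with a polynomial bound. Then $|\rho(t)|\ll e^{-ct}$, with constants depending only on these data.
\end{lemma}

\begin{proof}
Extend $\rho$ by zero. Let $\rho_\tau$ be its convolution with a smooth probability density rescaled to have support in $[-\tau,\tau]$. The Laplace transform of the density decays faster than any power of $\tau|b|$. Moving the contour in the inversion formula to $\operatorname{Re}\xi=-\epsilon$ gives $|\rho_\tau(t)|\ll\tau^{-C}e^{-\epsilon t}$. For $t\ge1$ and $\tau\le1/2$,
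\[
\rho_\tau(t-\tau)-C\tau^\beta\le\rho(t)\le\rho_\tau(t+\tau)+C\tau^\beta .
\]
Take $\tau=e^{-ct}/2$ with $c$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm criterion}]
(1) Let $\psi_1,\psi_2$ be real, with $C^\beta$ norm at most $1$ and mean zero. Define
\begin{gather*}
U(\omega):=e^{-\xi\chi^+(\omega)}\int_0^{r(\omega)}e^{\xi t}\psi_1(g^t\pi\omega)\,dt,\\
U'(\omega):=e^{\xi\chi^+(\omega)}\int_0^{r(\omega)}e^{-\xi t}\psi_2(g^t\pi\omega)\,dt .
\end{gather*}
Splitting orbits at their returns, for small $\operatorname{Re}\xi>0$ we get
\[
\hat\rho(\xi)\int r\,dm=I_0(\xi)+\sum_{n\ge1}\int U\,e^{-\xi S_nr^+}\,U'\circ\sigma^n\,dm .
\]
The term $I_0$ accounts for pairs of times in the same excursion. It is bounded and holomorphic on $|\operatorname{Re}\xi|\le\epsilon$ by Lemma \ref{lem gap}.

Taking differences of conditional expectations, write $U=\sum_{j\ge0}U_j$, where $U_j$ depends only on $\omega_{-j},\dots,\omega_j$. Each $U_j$ is holomorphic in $\xi$, and $|U_j|\ll(1+|b|)\vartheta^je^{2\epsilon|\omega_0|}$. Write $U'=\sum_{l\geq0}U'_l$ in the same way. By H\"older's inequality and \eqref{eq moment2}, the term indexed by $(n,j,l)$ is $O((1+|b|)^2\vartheta^{j+l}e^{C\epsilon n})$. For small $\epsilon$, the terms with $n\le j+l$ therefore have a holomorphic sum of size $O((1+|b|)^2)$. The terms with $n>j+l$ add up to
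\[
\sum_{j,l\ge0}\int e^{-\xi S_lr^+}\,U_l'\circ\sigma^l\cdot(1-\LL_\xi)^{-1}\LL_\xi^{j+1}\LL_0^j(U_j\circ\sigma^j)\,dm^+ .
\]
By \eqref{eq cylinder} and \eqref{eq moment2}, for small $\epsilon$ we have
\begin{gather*}
\|\LL_\xi^{j+1}\LL_0^j(U_j\circ\sigma^j)\|\ll(1+|b|)^2\vartheta^{j/2},\\
\|e^{-\xi S_lr^+}U'_l\circ\sigma^l\|_{L^1}\ll(1+|b|)\vartheta^{l/2}.
\end{gather*}
By Proposition \ref{prop resolvent}, $\hat\rho$ is meromorphic in the strip, with a polynomial bound away from $0$. Since $\mu_\phi$ is ergodic, $\xi\hat\rho(\xi)\to0$ as $\xi\downarrow0$, so there is no pole at $0$. The maximum principle gives a bound near $0$ which is uniform in $\psi_1,\psi_2$. As $\rho$ is uniformly $\beta$-H\"older, Lemma \ref{lem laplace} proves (1).

(2) Take $\phi=0$, so that $\varphi$ is cohomologous to $-hr$. By the proof of Lemma \ref{lem gap}, $-(h-\epsilon_0)r_0$ has negative pressure on $\Sigma_1$. So $\Sigma_1$ carries $O(e^{(h-\epsilon_0)T})$ periodic orbits of flow period at most $T$. By Theorem \ref{thm coding}(3), it is enough to count the prime periodic orbits $\gamma$ of $\sigma$ according to their flow periods $T_\gamma$. Put $\Theta(T):=\sum_{\gamma}\sum_{j\geq1,\,jT_\gamma\le T}T_\gamma$. For $\operatorname{Re}\xi>0$,
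\[
\mathcal D(\xi):=\int e^{-(h+\xi)T}d\Theta(T)=\sum_{n\ge1}\sum_{w\in\A^n}\LL_\xi^n(r^+1_{[w]})(w^\infty).
\]

We use Ruelle's telescoping argument \cite{Ru2}. For a letter $a$ let $d_a(f):=f(a^\infty)$. For a longer word let $d_w(f):=f(w^\infty)-f(\bar w^\infty)$, where $\bar w$ is $w$ without its last letter. Then $\|d_w\|\ll\vartheta^{\#w}$, and $f(w^\infty)$ is the sum of $d_{w'}(f)$ over the non-empty prefixes $w'$ of $w$. Hence
\[
\mathcal D(\xi)=\sum_wd_w\Big((1-\LL_\xi)^{-1}\LL_\xi^{\#w}(r^+1_{[w]})\Big).
\]
As in \eqref{eq cylinder}, $\|\LL_\xi^{\#w}(r^+1_{[w]})\|\ll(1+|b|)m[w]e^{2\epsilon|w|}$. So $\mathcal D$ is meromorphic in a strip, with a polynomial bound away from $0$.

By (1) the flow is weak mixing, and the prime orbit theorem \cite[Chapters 6 and 9]{PP} gives $\Pi(T)\sim e^{hT}/(hT)$. Thus $\rho(T):=e^{-hT}\Theta(T)-1/h$ tends to zero. Its Laplace transform $\mathcal D(\xi)/(h+\xi)-1/(h\xi)$ therefore has no pole at $0$. Since $\Theta$ is non-decreasing, Lemma \ref{lem laplace} applies and gives $\Theta(T)=e^{hT}/h+O(e^{(h-c)T})$. The terms with $j\ge2$ contribute $O(Te^{hT/2})$, and partial summation proves (2).
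\end{proof}

\section{Openness and density}\label{sec generic}

In this section, $\nu$ is fixed and (J) is no longer assumed. Fix a periodic point $z\in\Omega$ of period $T$, and let $F:=\hat g^T|_{\hat W(z)}$. Choose a chart of $\hat W(z)$ centered at $\jet(z)$, a small closed ball $B$ about $0$, and numbers $0<\theta_1<\theta_2<1$ such that
\[
\theta_1|e|<|DF(p)e|<\theta_2|e|\qquad(p\in B,\ e\ne0).
\]
Then $\|F^n\|_k\ll\theta_2^n$ for each $k$. Fix $j\in\N$ with $\theta_2^j<\theta_1$. We consider the following condition at $z$:
\begin{itemize}
\item[(P)] For some $k\ge j$, every $f\in C^k(B)$ vanishing on $\jet(\Omega)\cap\operatorname{Int}B$ has zero $j$-jet at $0$.
\end{itemize}
Applying (J) repeatedly shows that (J) implies (P).

\begin{prop}\label{prop open}
If $X$ satisfies (P), then every vector field $Y$ sufficiently $C^\infty$-close to $X$ satisfies (J) on $\Omega_Y$. In particular, (J) is an open condition.
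\end{prop}

\begin{proof}
Choose $k>j$ such that (P) holds for $C^{k-1}$ functions. Let $C$ be the constant of Lemma \ref{lem composition} for $\tau\le1$. Choose $G\in\N$ and $\epsilon>0$ with
\[
\tau:=2\|F^G\|_k\le1\qquad\text{and}\qquad C(\tau^j+\epsilon)\le\theta_1^G .
\]
By (P) and the Arzel\`a--Ascoli theorem, there are a finite set $E\subset\jet(\Omega)\cap\operatorname{Int}B$ and $\delta>0$ with the following property: if $\|f\|_k\le1$ and $|f|\le\delta$ on $E$, then $|D^if(0)|\le\epsilon$ for $i<j$. Hence there is $\theta>\theta_1$ such that
\begin{equation}\label{eq robust}
\|f\circ F'\|_k\le\theta_1^G\|f\|_k\qquad\text{and}\qquad|D(f\circ F')(0)|\ge\theta^G|Df(0)|
\end{equation}
whenever $F':B\to B$ fixes $0$ and is sufficiently $C^k$-close to $F^G$, and $f\in C^k(B)$ has a zero within distance $\delta$ of each point of $E$.

Let $Y$ be close to $X$. In the rest of the proof, $g^t$, $\Omega$, $\jet$, $z$ and $T$ refer to $Y$. For $v\in\Omega$ near $z$, use charts of $\hat W(v)$ centered at $\jet(v)$ and depending continuously on $(Y,v)$. By structural stability and the local product structure, in each of these charts $\jet(\Omega)$ comes within distance $\delta$ of every point of $E$.

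Suppose that a $C^k$ function $f$ near $\jet(v)$ in $\hat W(v)$ vanishes on $\jet(\Omega)$, and that $Df(\jet(v))\ne0$. The unstable manifold of the orbit of $z$ meets $\Omega\cap W^{ss}(v)$ in a dense set. After moving $v$ slightly in $\Omega\cap W^{ss}(v)$ and applying the flow, we may thus assume $v\in W^{uu}(z)$. Then $v_n:=g^{-nGT}v\to z$.

For large $n$, the function $f_n:=f\circ\hat g^{nGT}$ is defined on the ball $B$ in the chart of $\hat W(v_n)$, and it vanishes on $\jet(\Omega)$. Moreover, $f_{n+1}=f_n\circ F'_n$, where $F'_n$ fixes $0$ and is $C^k$-close to $F^G$. By \eqref{eq robust}, $\|f_n\|_k\ll\theta_1^{Gn}$ and $|Df_n(0)|\gg\theta^{Gn}$. This is a contradiction, so (J) holds with $k_0=k$.
\end{proof}

\begin{prop}\label{prop dense}
There are vector fields arbitrarily $C^\infty$-close to $X$ that satisfy (P).
\end{prop}

\begin{proof}
Choose $k>j$ with $\theta_2^k<\theta_1^j$, and consider the operator $\mathcal Kf:=f\circ F$ on $C^k(B)$. The functions with zero $(k-1)$-jet at $0$ form an invariant subspace of finite codimension. By Lemma \ref{lem composition}, the spectral radius of $\mathcal K$ on it is at most $\theta_2^k$. Hence there are $\varrho\in(\theta_2^k,\theta_1^j)$ and an invariant splitting $C^k(B)=\mathcal V\oplus\mathcal V'$ with the following properties: $d:=\dim\mathcal V$ is finite, all eigenvalues on $\mathcal V$ have modulus greater than $\varrho$, and the spectral radius on $\mathcal V'$ is less than $\varrho$. On $j$-jets at $0$, all eigenvalues of $\mathcal K$ have modulus at least $\theta_1^j$. So every element of $\mathcal V'$ has zero $j$-jet.

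No non-zero $f\in\mathcal V$ vanishes on a non-empty open set $O$. Otherwise $(\mathcal K|_{\mathcal V})^{-n}f$ would vanish on the open set $F^n(O)$, which tends to $0$. Normalizing and passing to a limit, we would get a non-zero element of $\mathcal V$ with zero $k$-jet at $0$. This is impossible since $\theta_2^k<\varrho$. Choosing points one at a time, we see that for a dense set of $(p_1,\dots,p_d)\in B^d$, evaluation at $p_1,\dots,p_d$ is injective on $\mathcal V$.

Suppose that such a tuple lies in $\jet(\Omega)\cap\operatorname{Int}B$. Let $f=f'+f''\in\mathcal V\oplus\mathcal V'$ vanish on this set. Then $\mathcal K^nf'(p_i)=-\mathcal K^nf''(p_i)=O(\varrho^n)$ for all $i$. Hence $\|\mathcal K^nf'\|_k=O(\varrho^n)$, and so $f'=0$. Thus (P) holds.

It remains to produce such a tuple by a perturbation which leaves $F|_B$ unchanged. Choose $v_1,\dots,v_d\in\Omega$ on distinct orbits homoclinic to the orbit of $z$, with $\jet(v_i)\in\operatorname{Int}B$. The forward orbit of the projection of $B$ to $M$ is a compact subset of the stable manifold of the orbit of $z$. So the backward orbit of $v_i$ contains a point $v_i'$ outside this set. Take disjoint small flow boxes around the points $v_i'$ which avoid this set, and such that the $i$th box meets the $d$ homoclinic orbits only in one segment through $v_i'$.

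In a flow box with coordinates $(v,t)$, replace $\partial_t$ by its image under
\[
(v,t)\longmapsto\big(v+\kappa(t)h_1(v),\,t+\kappa(t)h_2(v)\big).
\]
Here $\kappa$ is a fixed smooth function equal to $0$ near the entrance and to $1$ near the exit, and $h_1,h_2$ are $C^\infty$-small and compactly supported. This is a $C^\infty$-small perturbation supported in the box.

A small strong unstable disc of the homoclinic orbit just before the entrance is unchanged, because its backward orbit avoids all the boxes. On passing through the box it is displaced by $(h_1,h_2)$. It projects to an embedded disc in the $v$-coordinates, so its central part can be moved onto any $C^\infty$-close disc. Following the flow to $v_i$, we can therefore give it any prescribed jet $p_i\in B$ close to $\jet(v_i)$. The size of the perturbation tends to zero as $p_i\to\jet(v_i)$. The base point of $p_i$ is the continuation of the transverse homoclinic point $v_i$, so it belongs to the continued basic set. Choosing $(p_1,\dots,p_d)$ in the dense set above completes the proof.
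\end{proof}

\emph{Proof of Theorem \ref{thm main}.}
Let $\mathcal G$ be the interior of the set of $X\in\mathcal U$ satisfying (1) and (2). Each point of $\mathcal U$ has an open neighborhood on which a single integer $\nu$ satisfies \eqref{eq nu}. By Propositions \ref{prop open} and \ref{prop dense}, condition (J) for $X$ holds on an open and dense subset of this neighborhood. The same is true of condition (J) for $-X$. By Theorem \ref{thm criterion}, the intersection of these two sets lies in $\mathcal G$. Hence $\mathcal G$ is dense.
\qed

\end{document}
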